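\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\e}{\varepsilon}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\PP{\mathbb P}
\def\dist{\mathop{\rm dist}}
\def\Div{\mathop{\rm div}}

\title{Forced mean curvature flow through mushy layers\\ in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We consider interfaces in $\RR^d$ moving by mean curvature under a positive
random forcing, without the Lions--Souganidis coercivity condition. The moving
set consists of a bulk and of a `mushy layer' of thin fingers, and its behaviour
at large scales depends on the lifetime of this layer. In isotropic monotone
Poisson media, such as a smoothed Boolean model of any density, the layer is
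absorbed within one step of a coarse time discretization. We deduce stochastic
homogenization in every dimension, for all but countably many values of the
driving force. In the opposite direction, for every $d\ge3$ we construct a
positive forcing with a finite range of dependence for which the layer grows
linearly in time and homogenization fails.
\end{abstract}

\section{Introduction}
An interface driven by its mean curvature $\kappa$ and by a heterogeneous force
$c$ has outer normal velocity $V=c(x)-\kappa$. After scaling space and time by
$\e$, this motion is described by the superlevel sets of the solution of
\begin{equation}\label{eps}
u^\e_t=\e|Du^\e|\Div\Bigl(\frac{Du^\e}{|Du^\e|}\Bigr)
+c\Bigl(\frac x\e\Bigr)|Du^\e|,\qquad u^\e(\cdot,0)=u_0 .
\end{equation}
The problem homogenizes if $u^\e$ converges locally uniformly to the solution of
a first-order equation with constant coefficients. We always take $c$ bounded and
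Lipschitz, with $\inf c>0$. Much of the theory needs the stronger condition
\begin{equation}\label{LS}
\mathop{\rm ess\,inf}\,\bigl(c^2-(d-1)|Dc|\bigr)>0,
\end{equation}
which gives a Lipschitz bound on the arrival time of the front. The following is
known.

(i) ({\em coercive forcing}) Under (\ref{LS}), homogenization was proved by Lions
and Souganidis \cite{LS} for periodic media, and by Armstrong and Cardaliaguet
\cite{AC} for random media with a finite range of dependence.

(ii) ({\em dimension two}) For $d=2$ positivity suffices in periodic media, by
Caffarelli and Monneau \cite{CM}. Feldman \cite{Fe} obtained the flatness of
fronts and the existence of an effective speed in finite-range random media.

(iii) ({\em higher dimensions}) For $d\ge3$ positivity does not suffice in
periodic media \cite{CM}. Thin fingers may run ahead of the front, which then has
different head and tail speeds; see Gao and Kim \cite{GK}.

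These results leave open the case of a positive {\em random} forcing in dimension
$d\ge3$ without (\ref{LS}). The fingers of \cite{CM} travel along infinite
straight channels, and one may ask whether independence at large distances
removes them. The only related progress known to us is the work of Fischer and
Ingmanns \cite{FI} on sufficiently sparse obstacles, where the forcing may even
change sign.

\medskip
Our approach has a parallel in a study by Braides and Solci \cite{BS} of time-discrete
motions on a lattice with weak inclusions. They split the evolving set into a
bulky part and a mushy layer, and distinguish two regimes. In one the layer
disappears at the next time step, and in the other it accumulates over a
macroscopic region. We borrow their terms for an analogous decomposition and alternative for
(\ref{eps}). Here the bulk is the union of those balls in the set that are large
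enough to expand in any environment, and the mushy layer is what remains. If the
layer is converted into bulk within one coarse time step, then the head and the
tail of the front move together, and a single step can be iterated. We prove that
this happens in monotone Poisson media, and obtain homogenization in every
dimension for all driving forces outside a countable set (Theorem \ref{main}). We
also show that a finite range of dependence alone does not prevent the layer from
accumulating (Theorem \ref{counter}).

Several other ingredients have known origins. Local comparison between shifted
fronts is used in \cite{CM,GK,Fe}, and finite-size criteria for interfaces in
\cite{BT}. Sprinkling to create seeds is classical in percolation \cite{GM}.
Periodization in order to apply a sharp-threshold theorem \cite{FK,Ta} is a device
of Bollob\'as and Riordan \cite{BR}. Mean-convex neighbourhoods of graphs go back
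to Lawson and Michelsohn \cite{LM}.

\section{Random setting and statement of the problem}\label{setting}
Let $d\ge2$. We write $B_\rho(x)$ for the closed ball, $B_\rho=B_\rho(0)$,
$e=e_d$ and $H=\{x_d\le0\}$. Given $0<c_0<c_1$ and $\Lambda\ge1$, a forcing is
{\em admissible} if it is $\Lambda$-Lipschitz with values in $[c_0,c_1]$.

Consider (\ref{eps}) with $\e=1$. A closed set $E\subset\RR^d\times[0,\infty)$,
with sections $E(t)$, is a {\em subflow} if $1_E$ is a viscosity subsolution. A
relatively open set $U$ is a {\em superflow} if $1_U$ is a viscosity
supersolution. We use the following standard facts \cite{BSS,Gi}.

\smallskip
$\bullet$ Every bounded uniformly continuous datum has a unique solution $u$,
bounded and uniformly continuous on finite time intervals. Bounded semicontinuous
sub- and supersolutions that are ordered with $u$ at time $0$ remain so. The set
$\{u\ge a\}$ is a subflow and $\{u>a\}$ is a superflow.

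$\bullet$ Subflows, and complements of superflows, are stable under Kuratowski
convergence when the forcings converge locally uniformly.

\smallskip\noindent
We call a set of the form $\{u\ge a\}$ a {\em flow}. Let $E$ be a subflow with
forcing $c$, and let $c'\ge c$. By the first fact, $E$ remains in a superflow $U$
with forcing $c'$ if $\dist(E(0),U(0)^c)>0$. Since
$\{u\ge a\}=\bigcap_{a'<a}\{u>a'\}$, it also remains in any flow with forcing $c'$
which contains it at time $0$. Moreover,
\begin{equation}\label{shift}
E(t)+z+t\xi\ \hbox{ is a subflow for every forcing not smaller than }\
c(x-z-t\xi)+|\xi| .
\end{equation}
Set $\rho_0=2(d-1)/c_0$. Comparison with radial solutions gives, for admissible
forcings:

\smallskip
(B1) a flow containing $B_\rho(x)$, with $\rho\ge\rho_0$, contains
$B_{\rho+c_0t/2}(x)$ after any time $t$;

(B2) a subflow disjoint from $B_\rho(x)$ is disjoint from $B_{\rho-2c_1t}(x)$
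after time $t$, as long as this radius is at least $\rho_0$;

(B3) for a positive time depending only on $\rho$, a subflow disjoint from
$B_\rho(x)$ stays disjoint from $B_{\rho/2}(x)$, and a superflow containing
$B_\rho(x)$ still contains $B_{\rho/2}(x)$.

\smallskip\noindent
The {\em flow from $H$} is $W=\{u\ge0\}$ with $u_0=-\arctan x_d$. It satisfies
$\{x_d\le c_0t\}\subset W(t)\subset\{x_d\le c_1t\}$. Comparing it with its time
shifts shows that it is nondecreasing in $t$.

The {\em bulk} of a set is the union of the balls of radius $\rho_0$ that it
contains, and its {\em mushy layer} is the rest. By (B1) the bulk never recedes.
The next two lemmas, proved in Section \ref{structure}, show that a small gain in
the forcing makes comparison local, and allows a point of the mushy layer to turn
into bulk. Their constants depend only on $\delta,d,c_0,c_1,\Lambda$.

\begin{lemma}\label{local}
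Let $\delta\in(0,1)$ and $r=\delta/(4\Lambda)$. There is $K$ with the following
property. Let $E$ be a subflow and $U$ a flow, with admissible forcings $c$ and
$c'$. Let $t\ge1$, $R\ge0$ and $B=B_{R+Kt}(x_0)$. If
$$c+\delta\le c'\ \hbox{ on }B,\qquad (E(0)\cap B)+B_r\subset U(0),$$
then $(E(t)\cap B_R(x_0))+B_r\subset U(t)$.
\end{lemma}

\begin{lemma}\label{mushy}
Let $\delta\in(0,1)$. There are $R_1$ and $\tau$ with the following property. Let
$W,W'$ be the flows from $H$ with admissible forcings $c$ and $c'\ge c+\delta$,
and let $x\in W(t)$. Then
\begin{enumerate}
\item[{\rm a}.] $W(t)$ meets $\partial B_\rho(x)$ whenever $0<\rho<x_d$;
\item[{\rm b}.] if $c'\ge\sup c+2\delta$ on $B_{R_1}(x)$, then
$B_{\rho_0}(x)\subset W'(t+\tau)$.
\end{enumerate}
\end{lemma}

We now describe the media. Let $G$ be a real function on the closed subsets of
$\RR^d$ such that

\smallskip
(G1) $G$ is invariant under rotations, and $G(Z)$ depends only on $Z\cap B_1$;

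(G2) $G$ is $\Lambda$-Lipschitz for the Hausdorff distance;

(G3) $G$ is monotone (nondecreasing or nonincreasing) with respect to inclusion.

\smallskip\noindent
We normalize $\min G=0$ and set $G_*=\max G$. Given a Poisson process $\Pi$ of
intensity $\lambda>0$ and a {\em driving force} $F>0$, we let
\begin{equation}\label{model}
c(x)=F+G(\Pi-x).
\end{equation}
The main example is $c(x)=F+f(\dist(x,\Pi))$, with $f$ monotone, Lipschitz and
constant on $[1,\infty)$. It describes obstacles if $f$ is nondecreasing, and
regions of stronger forcing if $f$ is nonincreasing.

\begin{theorem}\label{main}
Let $d\ge2$, $\lambda>0$, and let $G$ satisfy {\rm(G1)--(G3)}. There is a
deterministic nondecreasing function $s$ on $(0,\infty)$, with
$F\le s(F)\le F+G_*$, such that the following holds for every $F>0$. Almost
surely, for every bounded uniformly continuous $u_0$, the half-relaxed limits
$\underline u$ and $\overline u$ of the solutions of {\rm(\ref{eps})},
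{\rm(\ref{model})} satisfy
\begin{equation}\label{bounds}
\max_{|y-x|\le s(F-)t}u_0(y)\le\underline u(x,t)\le\overline u(x,t)
\le\max_{|y-x|\le s(F)t}u_0(y).
\end{equation}
In particular, for all but countably many $F>0$, almost surely $u^\e$ converges
locally uniformly to the viscosity solution of $u_t=s(F)|Du|$, $u(\cdot,0)=u_0$.
\end{theorem}

\begin{theorem}\label{counter}
Let $d\ge3$. There are $F_0>0$ and a stationary isotropic random field $g\ge0$,
uniformly bounded, uniformly Lipschitz and with a finite range of dependence, with
the following property. If $c=F+g$ with $0<F\le F_0$, and $u_0=-\arctan x_d$, then
almost surely there is no sequence $\e_j\to0$ along which $u^{\e_j}$ converges
locally uniformly.
\end{theorem}

\begin{remark}[range of the forcing]\rm
For $c=F+\min\{\dist(x,\Pi),1\}$, condition (\ref{LS}) means $F>\sqrt{d-1}$.
Theorem \ref{main} applies for arbitrarily small $F>0$ and at every density
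$\lambda$. Theorem \ref{counter} concerns a whole interval of values of $F$, so
the conclusion of Theorem \ref{main} is false for general finite-range media.
\end{remark}

\begin{remark}[what is not proved]\rm
We do not know whether $s$ is continuous. At a jump of $s$ we only obtain
(\ref{bounds}). We give no rate of convergence, and we treat neither anisotropic
laws nor forcings that change sign.
\end{remark}

\section{Description of the mushy layer}\label{structure}
\begin{proof}[Proof of Lemma {\rm\ref{local}}.]
It is enough to find $K$ such that the statement holds with $R=0$, $x_0=0$,
$t\in[1,2]$ and $B=B_K$. Indeed, in general we split $[0,t]$ into
$\lfloor t\rfloor$ equal steps and reduce the radius by $K$ at each step.

Suppose that no such $K$ exists. Then for $K_j\to\infty$ there are
$E_j,U_j,c_j,c'_j$ satisfying the hypotheses on $B_{K_j}$, times $t_j\in[1,2]$
with $0\in E_j(t_j)$, and points $y_j\in B_r\setminus U_j(t_j)$. Since a flow is
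an intersection of superflows, we may replace $U_j$ by a larger superflow that
still omits $(y_j,t_j)$.

Along a subsequence $t_j\to t$, $y_j\to y$, and the forcings converge locally
uniformly to $c,c'$ with $c+\delta\le c'$ on $\RR^d$. We may also assume that
$E_j\to E$ and $U_j^c\to U^c$ in the Kuratowski sense in space-time. Then $E$ is a
subflow for $c$, $U$ is a superflow for $c'$, $0\in E(t)$ and $y\notin U(t)$. By
(B3), each point of $E(0)$ is a limit of points of $E_j(0)$, and each point of
$U(0)^c$ is a limit of points of $U_j(0)^c$. Hence $\dist(E(0),U(0)^c)\ge r$.

Let $\xi=y/t$, so that $|\xi|\le r$. For $0\le t'<3$ we have
$$c(x-t'\xi)+|\xi|\le c(x)+3\Lambda r+r\le c'(x).$$
By (\ref{shift}) and comparison, $E(t)+t\xi\subset U(t)$. Thus $y\in U(t)$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{mush}}\kern-0pt\relax.]\renewcommand{\qedsymbol}{}
\end{proof}
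\vspace{-2.2\baselineskip}
\noindent\hspace{10em}

a. Suppose that $W(t)$ misses $\partial B_\rho(x)$. Since $W$ is closed and
nondecreasing, it misses this sphere on a time interval $[0,t')$ with $t'>t$.
There $W(\cdot)\cap B_\rho(x)$ is a subflow, because the definition is local. It
is empty at time $0$, hence always empty by comparison with $u\equiv0$. This
contradicts $x\in W(t)$.

b. For $|z|\le r$, the set $W+z$ is a subflow for $c'$ by (\ref{shift}). It starts
inside $W'(t_0)$, where $t_0=r/c_0$. Therefore
\begin{equation}\label{sep}
W(t)+B_r\subset W'(t+t_0).
\end{equation}
Let $\tau_1=\max\{1,\rho_0/\delta\}$ and $R_1=(\delta+K)\tau_1$. For
$|\xi|\le\delta$ set
$$E(t')=W(t+t')+t'\xi,\qquad U(t')=W'(t+t_0+t').$$
By (\ref{shift}), $E$ is a subflow for the constant forcing $\sup c+\delta$. Since
$W$ is nondecreasing, $x+\tau_1\xi\in E(\tau_1)$. By (\ref{sep}) we can apply
Lemma \ref{local} with centre $x$, time $\tau_1$ and $R=\delta\tau_1$, and we get
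$x+\tau_1\xi\in U(\tau_1)$. As $\xi$ is arbitrary,
$B_{\rho_0}(x)\subset W'(t+\tau)$ with $\tau=t_0+\tau_1$.\hfill$\square$

\section{The iteration procedure}\label{iteration}
Fix $F,\lambda$, and set $c_0=F/2$ and $c_1=2F+G_*$. Let $1/\delta$ be a large
integer, so that $\delta\le 1/(4d)$ and all the forcings below are admissible. In
this section and the next, $C$ denotes constants that may depend on $d,F,G$ but
not on $\delta$, unless we say otherwise.

Divide $\RR^d$ into the cells $hi+[0,h)^d$, $i\in\ZZ^d$, where
$h=\delta/(\Lambda\sqrt d)$. If $G$ is nondecreasing, we call a cell {\em
favourable} when it is occupied by a point of the process. If $G$ is
nonincreasing, we call it favourable when it is empty. The indicators $\omega_i$
of favourable cells are independent Bernoulli variables, with a parameter
$p(\lambda)\in(0,1)$ that is strictly monotone in $\lambda$. Choose
$k_+,k_-\in\{1-\delta,1+\delta\}$ so that, with $\lambda_\pm=\lambda k_\pm^d$,
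$$p_-:=p(\lambda_-)<p_0:=p(\lambda)<p_+:=p(\lambda_+).$$

Let $b$ be a large multiple of $h$, and let $K_1$ be an even integer, to be chosen
below independently of $b$. Set
$$L=b/\delta,\qquad M=K_1L,\qquad \ell=\sqrt d\,b,\qquad D_y=B_\ell(y).$$
Given $\omega$ on the cells of the {\em window} $[-M/2,M/2)^d$, extend it
periodically. Let $Z[\omega]$ be the set of centres of the occupied cells, and put
$c[\omega](x)=F+G(Z[\omega]-x)$. This forcing is nondecreasing in $\omega$. By
(G1) and (G2), if $\omega$ is read from a point process $\Pi$, then
\begin{equation}\label{approx}
|c[\omega](x)-F-G(\Pi-x)|\le\delta\quad\hbox{if $B_2(x)$ lies in the window.}
\end{equation}
For the same reason,
\begin{equation}\label{hot}
c[\omega](x)\ge F+G_*-\delta\quad
\hbox{if $\omega=1$ on all cells meeting $B_2(x)$.}
\end{equation}
We denote by $W[\omega]$ and $W'[\omega]$ the flows from $H$ with forcings
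$c[\omega]$ and $c[\omega]+3\delta$, and by $\PP_p$ the product measure with
parameter $p$.

The following proposition describes one step. Part (i) concerns the head of the
front and part (ii) its bulk, and the same time $t_*$ appears in both.

\begin{proposition}\label{step}
Let $C_1=1+6\sqrt d/c_0$ and $\eta>0$. If $b$ is large enough, there is
$t_*\in[L/c_1,L/c_0]$ such that
\begin{enumerate}
\item[{\rm(i)}] $\PP_{p_-}\bigl(W[\omega](t)\subset\{x_d<L\}
\hbox{ for all }t<t_*\bigr)\ge1-\eta$;
\item[{\rm(ii)}] $\PP_{p_+}\bigl(D_{Le}\subset W'[\omega](t_*+C_1b)\bigr)\ge1-\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T(\omega)\in[L/c_1,L/c_0]$ be the first time at which $W[\omega]$ meets
$\{x_d\ge L\}$. It is attained, by periodicity. It is nonincreasing in $\omega$
and invariant under horizontal translations of the cells. Let $t_*$ be a median of
$T$ under $\PP_{p_0}$, and fix $p_1\in(p_0,p_+)$.

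{\em The head.} Let $A$ be an increasing event depending on finitely many cells,
and let $I_i$ be the probability that cell $i$ is pivotal for $A$. Russo's formula
and Talagrand's inequality \cite[Corollary 1.2]{Ta} state that, for
$p\in[p_-,p_+]$,
$$\frac d{dp}\PP_p(A)=\sum_iI_i\ge
a\,\PP_p(A)(1-\PP_p(A))\log\frac1{\max_iI_i},$$
where $a>0$ depends only on $p_\pm$. For $A=\{T\le t_*\}$ and $A=\{T<t_*\}$, each
influence is shared by at least $m=(M/h)^{d-1}$ cells. Hence either
$\max_iI_i\le m^{-1/2}$ or $\sum_iI_i\ge m^{1/2}$. In both cases, for large $m$,
the derivative is at least $\frac a2\log m\cdot\PP_p(A)(1-\PP_p(A))$. Integrating
from $p_0$, we find that as $b\to\infty$
\begin{equation}\label{sharp}
\PP_{p_-}(T<t_*)\to0,\qquad\PP_{p_1}(T\le t_*)\to1 .
\end{equation}
This proves (i).

{\em The position of a finger.} Since $W[\omega](T-1)\subset\{x_d<L\}$, comparison
with the constant forcing $c_1$ gives $W[\omega](T)\subset\{x_d\le L+c_1\}$. So,
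if $T\le t_*$ and $b\ge c_1$, the set $W[\omega](t_*)$ meets one of the
$k=(K_1/\delta)^{d-1}$ horizontal translates of
$$Q=[-b/2,b/2]^{d-1}\times[L,L+b]$$
that cover a period. These $k$ events are increasing and have equal probabilities.
By Harris' inequality and (\ref{sharp}),
$$\PP_{p_1}\bigl(W[\omega](t_*)\cap Q=\emptyset\bigr)
\le\PP_{p_1}(T>t_*)^{1/k}\to0 .$$

{\em The absorption of the mushy layer.} Realize $\PP_{p_+}$ as the law of
$\omega'=\max\{\omega,\zeta\}$, where $\omega$ has law $\PP_{p_1}$ and $\zeta$ is
an independent Bernoulli field of parameter $(p_+-p_1)/(1-p_1)$. Condition on an
$\omega$ for which there is $x_0\in W[\omega](t_*)\cap Q$. By Lemma \ref{mushy}a
we can choose, as functions of $\omega$ alone, points $x_j\in W[\omega](t_*)$ with
$$|x_j-x_0|=j(2R_1+6),\qquad 1\le j\le b/(2R_1+6).$$
Consider the events that $\zeta=1$ on all cells meeting $B_{R_1+2}(x_j)$. They
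involve disjoint sets of cells, also modulo the period, and their probabilities
are bounded below independently of $b$. Hence one of them occurs with probability
tending to $1$. For the corresponding $j$, (\ref{hot}) gives
$$c[\omega']+3\delta\ge F+G_*+2\delta\ge\sup c[\omega]+2\delta
\quad\hbox{on }B_{R_1}(x_j).$$
By Lemma \ref{mushy}b, $W'[\omega'](t_*+\tau)$ contains $B_{\rho_0}(x_j)$. Since
$|x_j-Le|\le2\ell$, by (B1) it contains $D_{Le}$ after a further time $6\ell/c_0$.
For $b\ge\tau$ this proves (ii).
\end{proof}

We now fix the constants. Choose an integer $K_2\ge2+K(1/c_0+C_1)$, so that for
large $b$
\begin{equation}\label{K2}
2\ell+1+Kt\le K_2L\qquad\hbox{for }t\le t_*+C_1b,
\end{equation}
and set $K_1=2K_2+6$. Let $\Pi_\pm$ be Poisson processes of intensities
$\lambda_\pm$, and let
$$c^+(x)=F+5\delta+G(\Pi_+-x),\qquad c^-(x)=F-2\delta+G(\Pi_--x).$$
The points of $b\ZZ^d$ are called {\em sites}. Every point of $\RR^d$ is within
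$\ell/2$ of a nearest site.

$\bullet$ For $c^+$, a site $y$ is {\em good} if the event in (ii) holds for the
cells of $\Pi_+$ seen from the base point $o=y-Le$.

$\bullet$ For $c^-$, a site $y$ is {\em good} if the event in (i) holds for the
cells of $\Pi_-$ seen from the base point $o=y-(L+db)e$.

\noindent In both cases the window centred at $o$ contains $B_{K_2L+2}(y)$.

A {\em chain} is a sequence of distinct sites with steps of length at most $K_2L$.
There is a number $D$, independent of $b$, that bounds both the number of possible
steps and the number of sites whose windows meet a given window. Among any $j$
sites, at least $j/D$ have disjoint windows. Therefore the probability that some
chain of $N$ sites with a given starting point has more than $\delta N$ bad sites
is at most
\begin{equation}\label{chain}
D^N2^N\eta^{\delta N/D}\le\exp(-N),
\end{equation}
provided that $\eta$ is small. We fix such an $\eta$. Then we fix $b>2$ so large
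that Proposition \ref{step} and (\ref{K2}) hold, $L\ge4c_1$, and
$\ell/2\ge\max\{\rho_0,\sqrt d+1\}$. Finally we set
$$v=L/t_*\in[c_0,c_1],\qquad K_3=K_2+3.$$

\begin{proposition}\label{planar}
For large $n$, each of the following statements holds outside an event of
probability at most $\exp(-n/(2L))$.
\begin{enumerate}
\item[$(+)$] Every flow $U$ with forcing $c^+$ and $H\cap B_{K_3n}\subset U(0)$
contains $B_{\ell/2}(ne)$ at time $n/(v-C\delta)$.
\item[$(-)$] Every subflow $E$ with forcing $c^-$ and
$E(0)\cap B_{K_3n}\subset H$ is disjoint from $B_{\ell/2}(ne)$ up to time
$n/(v+C\delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y_0$ be a site nearest to $ne$, so that $B_{\ell/2}(ne)\subset D_{y_0}$.

$(+)$ Let $\sigma(y)$ be the first time at which $U$ contains $D_y$. By (B1) the
inclusion persists afterwards. Given a site $y$ with base point $o$, put
$$t=\max\{\sigma(y'):\ |y'-y|\le K_2L,\ y'_d\le o_d\}.$$
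Then $U(t)$ contains $D_o$, and (B1) gives $\sigma(y)\le t+2L/c_0$. Moreover,
$U(t)$ contains $\{x_d\le o_d+1\}\cap B_{K_2L-\ell}(y)$. If $y$ is good, we apply
Lemma \ref{local} to the subflow $o+W'[\omega]$ and the flow $U(t+\cdot)$, with
centre $y$, $R=\ell$ and time $t_*+C_1b$. Its hypotheses hold by (\ref{approx})
and (\ref{K2}), and we obtain
$$\sigma(y)\le t+t_*+C_1b .$$
Starting from $y_0$, let $y_{i+1}$ realize the maximum associated with $y_i$. The
height decreases by at least $L$ at each step, so this is a chain. After
$N=\lceil(n+2\ell)/L\rceil$ steps we have $D_{y_N}\subset H\cap B_{K_3n}$, that
is, $\sigma(y_N)=0$. Outside the event in (\ref{chain}), and since $b=\delta L$,
$$\sigma(y_0)\le N(t_*+C_1b)+\delta N\frac{2L}{c_0}\le\frac n{v-C\delta}.$$

$(-)$ Now let $\sigma(y)$ be the first time at which $E$ meets $D_y$, and put
$$t=\min\{\sigma(y'):\ |y'-y|\le K_2L,\ y'_d\ge o_d\}.$$
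Suppose that $t>0$, and let $0\le t'<t$. Then $E(t')$ is disjoint from
$\{x_d\ge o_d-1\}\cap B_{K_2L-\ell}(y)$, and in particular from $B_L(y)$. By (B2),
$\sigma(y)\ge t+L/(4c_1)\ge t+1$. If $y$ is good, we apply Lemma \ref{local} to the
subflow $E(t'+\cdot)$ and the flow $o+W[\omega]$, again using (\ref{approx}) and
(\ref{K2}). For $1\le t''<t_*$ it gives
$$E(t'+t'')\cap D_y\subset o+W[\omega](t'')\subset\{x_d<o_d+L\}.$$
The last set is disjoint from $D_y$. Hence $\sigma(y)\ge t+t_*$.

We may assume that $\sigma(y_0)<\infty$. Let $y_{i+1}$ realize the minimum
associated with $y_i$, for $i<N=\lfloor(n-2\ell)/(L+db)\rfloor$. The height
decreases by at most $L+db$ at each step. Thus every $D_{y_i}$, $i\le N$, lies in
$B_{K_3n}\setminus H$, and $\sigma(y_i)>0$. The preceding estimates then apply at
each step. In particular $\sigma(y_i)$ is strictly decreasing, and the sites form
a chain. Outside the event in (\ref{chain}),
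$$\sigma(y_0)\ge(1-\delta)Nt_*>\frac n{v+C\delta}.$$
In both cases $N\ge n/(2L)$ for large $n$, which gives the probability bound.
\end{proof}

\section{Case of a short-lived layer}
In this section we prove Theorem \ref{main}. We say that a random forcing is {\em
$w$-fast} if, almost surely, the following holds for all $x\in\RR^d$, $\rho,t>0$
and all large real $N$: every flow containing $B_{N\rho}(Nx)$ at time $0$ contains
$B_{N(\rho+wt)}(Nx)$ at time $Nt$. We say that it is {\em $w$-slow} if, almost
surely, for all $x$, $t>0$, $\rho>wt$ and all large $N$, every subflow disjoint
from $B_{N\rho}(Nx)$ at time $0$ is disjoint from $B_{N(\rho-wt)}(Nx)$ up to time
$Nt$. By comparison, the first property is preserved when the forcing increases,
and the second when it decreases.

\begin{proposition}\label{balls}
Let $F>0$, and let $\delta$ and $v$ be as in Section {\rm\ref{iteration}}. Then
$F+C\delta+G(\Pi-x)$ is $(v-C\delta)$-fast, and $F-C\delta+G(\Pi-x)$ is
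$(v+C\delta)$-slow.
\end{proposition}

\begin{proof}
We first consider $c^\pm$, whose laws are invariant under translations and
rotations. For each integer $n$, fix a symmetric $1/n$-net of the unit sphere with
polynomially many points. By the Borel--Cantelli lemma, almost surely for all
large $n$, Proposition \ref{planar} holds simultaneously with any point
$o\in\ZZ^d\cap B_{n^2}$ in place of the origin and any vector $\xi$ of the net in
place of $e$. Denote the speeds in $(+)$ and $(-)$ by $w_1$ and $w_2$.

Let $R\ge n^{5/4}$ and $B_R(x_0)\subset B_{n^2/2}$. Given $|\nu|=1$ and
$0\le a\le R-n^{4/5}$, choose $o\in\ZZ^d$ within $\sqrt d$ of $x_0+a\nu$, and $\xi$
in the net within $1/n$ of $\nu$. For large $n$,
\begin{equation}\label{geom}
\{x\in B_{K_3n}(o):\ (x-o)\cdot\xi\le0\}\subset B_R(x_0).
\end{equation}
Indeed, such points satisfy $|x-x_0|^2\le a^2+C'a+C'n^2$, with $C'$ depending on
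$K_3$ and $d$. On the other hand $R^2-a^2\ge Rn^{4/5}$, while $a\le R$ and
$n^2\le Rn^{3/4}$.

Suppose that a flow with forcing $c^+$ contains $B_R(x_0)$. By (\ref{geom}) and
$(+)$, after time $n/w_1$ it contains $x_0+(a+n)\nu$, because this point is within
$\sqrt d+1$ of $o+n\xi$. Together with (B1), this shows that it then contains
$B_{R+n-n^{4/5}}(x_0)$.

Suppose instead that a subflow with forcing $c^-$ is disjoint from $B_R(x_0)$. By
(\ref{geom}) and $(-)$, applied in the direction $-\xi$, it omits $x_0+(a-n)\nu$
for a time $n/w_2$. So it is disjoint from $B_{R-n-n^{4/5}}(x_0)$ during that time.

We iterate these two statements with $n=\lfloor N^{2/3}\rfloor$, for which
$n^{5/4}\ll N\ll n^2$. It follows that $c^+$ is $w$-fast for every $w<w_1$, and
that $c^-$ is $w$-slow for every $w>w_2$.

It remains to return to the intensity $\lambda$. If $E(t)$ is a flow or a subflow
with forcing $c$, then $kE(t/k^2)$ is one with forcing $c(x/k)/k$. This scaling
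divides speeds by $k$. The process $\Pi=k_\pm\Pi_\pm$ has intensity $\lambda$, and
by (G1) and (G2)
$$\Bigl|\frac1{k_\pm}\,c^\pm\Bigl(\frac x{k_\pm}\Bigr)-F-G(\Pi-x)\Bigr|\le C\delta .$$
The conclusion follows by monotonicity.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}.]
Let $s(F)$ be the infimum of the $w$ for which (\ref{model}) is $w$-slow, and let
$s_*(F)$ be the supremum of the $w$ for which it is $w$-fast. Both functions are
nondecreasing. Comparison with constant forcings gives $F\le s(F)\le F+G_*$. Given
$F'<F$, apply Proposition \ref{balls} at an intermediate value of the driving
force. For small $\delta$ it yields
$$s(F')\le v+C\delta\le s_*(F)+2C\delta.$$
Hence $s(F-)\le s_*(F)$. We work on the event of probability one on which
(\ref{model}) is $w$-fast for all rational $w<s(F-)$ and $w$-slow for all rational
$w>s(F)$. The superlevel sets of $u^\e$, dilated in space and time by $N=1/\e$,
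are flows.

Fix $(x,t)$ with $t>0$, and let $a$ be smaller than the left-hand side of
(\ref{bounds}). There are a rational $w<s(F-)$, a time $t'<t$, a radius $\rho>0$
and a point $y$ such that $|y-x|\le wt'$ and $u_0\ge a$ on $B_\rho(y)$. For small
$\e$, the set $\{u^\e\ge a\}$ contains $B_{\rho+wt'}(y)$ at time $t'$, and at all
later times by (B1). Thus $\underline u(x,t)\ge a$. For $t=0$, (B1) alone gives
the same conclusion.

Now let $a$ be larger than the right-hand side of (\ref{bounds}). There are a
rational $w>s(F)$, a time $t'>t$ and a radius $\rho>wt'$ such that $u_0<a$ on
$B_\rho(x)$. For small $\e$ we have $u^\e<a$ on $B_{\rho-wt'}(x)\times[0,t']$, so
that $\overline u(x,t)\le a$.

This proves (\ref{bounds}). Outside a countable set $s(F-)=s(F)$. Then
$\underline u=\overline u$ is given by the Hopf--Lax formula for $u_t=s(F)|Du|$,
and the convergence is locally uniform.
\end{proof}

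\section{Case of a persistent layer}
In this section we prove Theorem \ref{counter}. The forcing will be large on a
thin random network, which we enclose in a mean-convex set. Fingers travel quickly
along the network but cannot spread out from it.

\medskip
{\em The network.} Let $\theta\in(0,1)$. A finite set $Y$ is {\em
$\theta$-generic} if the following distances are all at least $\theta$: between
two points of $Y$; between a point and a segment joining two other points; and
between two segments with four distinct endpoints in $Y$. Let $\Pi$ be a Poisson
process of intensity $\lambda$. A point $p\in\Pi$ is {\em regular} if
$\Pi\cap B_4(p)$ is $\theta$-generic. Let $\Gamma$ be the union of the regular
points and of the segments of length at most $1$ joining them. Non-incident
vertices and edges of $\Gamma$ are at distance at least $\theta$. Edges with a
common vertex form an angle of at least $\theta$.

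Let $\beta=1/(3\sqrt d)$. Call $(i,j)\in\ZZ^2$ open if the cube
$\beta(ie_1+je+[0,1)^d)$ contains a regular point. The range of dependence of this
field does not depend on $\lambda$ and $\theta$. Since $d\ge3$, almost surely
$\Pi\cap B_5$ is $\theta$-generic for all small $\theta$. So the probability of
being open is as close to $1$ as we wish if we take first $\lambda$ large and then
$\theta$ small. By \cite{LSS}, the open sites then dominate a supercritical
oriented site percolation with steps $(\pm1,1)$. Points in consecutive cubes are
at distance at most $1$. By ergodicity, almost surely $\Gamma$ contains an
infinite path $p_0,p_1,\dots$ with
\begin{equation}\label{path}
B_1(p_0)\subset H,\qquad (p_j)_d\ge(p_0)_d+(j-1)\beta .
\end{equation}

{\em A mean-convex neighbourhood.} Write $x=(x',z)$ and $\varrho=|x'|$. Consider a
graph $z=z(\varrho)$ whose upward unit normal has radial component
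$m(\varrho)/\varrho^{d-2}$. Its mean curvature is $m'(\varrho)/\varrho^{d-2}$, and
the upper unit hemisphere corresponds to $m=\varrho^{d-1}$. Let
$\varrho_1=\theta/10$, and choose $r_1>0$ with $r_1^{d-2}<\varrho_1^{d-1}$. On
$(r_1,\varrho_1]$ choose a smooth $m$ with $m'>0$ and $m<\varrho^{d-2}$, such that
$$m=\varrho^{d-1}\ \hbox{ near }\varrho_1,\qquad
m=\varrho^{d-2}\bigl(1-(\varrho-r_1)^{3/2}\bigr)\ \hbox{ near }r_1 .$$
The corresponding graph leaves the unit sphere at $\varrho=\varrho_1$. It reaches
$\varrho=r_1$ at a finite height $z_1$, with $\varrho-r_1$ of order $(z_1-z)^4$,
and there it joins the cylinder $\{\varrho=r_1\}$ in a $C^2$ way. We obtain a ball
with a neck and a tube attached, whose mean curvature has a positive lower bound.
It differs from the ball only inside a cone of half-angle $\theta/5$.

Scale this model by a small factor. Place a ball at each vertex of $\Gamma$, a
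neck at both ends of each edge, and a tube between the two necks. By the
separation properties of $\Gamma$ the pieces do not interfere. They form a closed
set $\mathcal N$ with $C^2$ boundary, and there are deterministic constants
$r_0,s_0,F_0\in(0,1)$ and $C$ with the following properties, where
$\rho=\dist(\cdot,\mathcal N)$:

$\bullet$ $\Gamma+B_{2r_0}\subset\mathcal N$;

$\bullet$ on $\{0<\rho<s_0\}$ the function $\rho$ is $C^2$, $|D^2\rho|\le C$ and
$\Delta\rho\ge F_0$;

$\bullet$ every unit ball contains a point with $\rho\ge s_0$.

\noindent The last property holds by a volume count if the scaling factor and $s_0$
are small, since a ball of radius $2$ meets a bounded number of vertices and
edges. For $A>0$, to be chosen, define
$$g(x)=A\min\bigl\{1,\ (2-\dist(x,\Gamma)/r_0)^+\bigr\}.$$
This field is stationary, isotropic, bounded and Lipschitz, with a finite range of
dependence. It equals $A$ on $\Gamma+B_{r_0}$ and vanishes outside $\mathcal N$.
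Let $c=F+g$ with $0<F\le F_0$.

\medskip
{\em The bulk is slow.} Take a smooth nonincreasing $\gamma\ge0$ with
$\gamma(\rho)=\log(s_0/\rho)$ for $\rho\le s_0/2$ and $\gamma(\rho)=0$ for
$\rho\ge3s_0/4$. Outside $\mathcal N$ set
$$\Phi(x,t)=V_0t+\gamma(\rho(x))-x_d+1 .$$
Where $\rho\le s_0/2$ we have, with $q=1/\rho\ge2$,
$$D\Phi=-qD\rho-e,\qquad D^2\Phi=q^2D\rho\otimes D\rho-qD^2\rho .$$
The component of $\nu=D\Phi/|D\Phi|$ orthogonal to $D\rho$ has length at most
$2/q$, and $D^2\rho\,D\rho=0$. Therefore
$${\rm tr}\bigl((I-\nu\otimes\nu)D^2\Phi\bigr)+F|D\Phi|
\le4-qF_0+\frac{4C}q+F(q+1)\le5+2C .$$
Where $\rho\ge s_0/2$, both $D\Phi$ and $D^2\Phi$ are bounded. Hence $\Phi$ is a
supersolution outside $\mathcal N$ for some $V_0$ {\em independent of $A$ and
$F$}. Since $\Phi\to+\infty$ at $\partial\mathcal N$, the set
$\mathcal N\cup\{\Phi>0\}$ is a superflow. At time $0$ it contains $\{x_d<1\}$.
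The same holds with any constant added to $\Phi$ and the half-space shifted
accordingly. Comparing with each superlevel set of $u^\e$, we get
$$u^\e(x,t)\le-\arctan(x_d-V_0t-\e)\qquad\hbox{whenever }\rho(x/\e)\ge s_0 .$$
Such points meet every ball of radius $\e$. So any locally uniform limit $u$ of a
sequence $u^{\e_j}$ satisfies
\begin{equation}\label{tail}
u(x,1)<0\qquad\hbox{if }x_d>V_0 .
\end{equation}

{\em The mushy layer is fast.} Choose $A\ge2(d-1)/r_0$ with $\beta A/2>V_0$.
Consider a ball of radius $r_0$ whose centre moves along the path (\ref{path})
with speed $A/2$. On its boundary the normal velocity is at most
$A/2\le c-(d-1)/r_0$. It is therefore a subflow starting in $H$, and it remains in
the flow from $H$. By time $1/\e$ it has crossed at least $A/(2\e)-1$ edges. Hence
there are points $x^\e$, bounded as $\e\to0$, such that
$$u^\e(x^\e,1)\ge0,\qquad\liminf_{\e\to0}x^\e_d\ge\beta A/2>V_0 .$$
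This is incompatible with (\ref{tail}), and Theorem \ref{counter} is proved.
\hfill$\square$

\end{document}
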